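\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\sqrt{\varepsilon}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cv}{\mathfrak c}
\newcommand{\cp}{\mathfrak c_p}
\newcommand{\hc}{\mathsf c}
\newcommand{\hk}{\mathsf k}
\newcommand{\uu}{\mathbf u}
\newcommand{\ww}{\mathbf w}
\newcommand{\nn}{\mathbf n}
\newcommand{\bA}{\mathbf A}
\newcommand{\bg}{\mathbf g}
\newcommand{\bU}{\mathbf U}
\newcommand{\bS}{\mathbf S}
\newcommand{\bD}{\mathbf D}
\newcommand{\bR}{\overline R}
\newcommand{\hth}{\hat\theta}
\newcommand{\hv}{\hat v}
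\newcommand{\hZ}{\hat Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}
\title[Large solutions of the full gas-liquid problem]{Global large solutions of the full free boundary problem for a spherical gas bubble, and validity of the uniform-pressure model for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper treats a spherical bubble of viscous, heat-conducting ideal gas inside a bounded layer of incompressible, viscous, heat-conducting liquid, with surface tension on both free surfaces. The existing stability theory concerns small perturbations in Prosperetti's approximate model, in which the gas pressure is uniform and the liquid is isothermal. We work with the full Navier--Stokes--Fourier problem. Let $\eps$ be the ratio of the gas density to the liquid density. The radius and the gas velocity, density and temperature may start arbitrarily far from equilibrium, and the data may be ill-prepared. We prove that, if $\eps$ is small in terms of the size of the data, there is a unique global strong solution, and that it converges to equilibrium at an exponential rate independent of $\eps$ and of the data. We also prove that it stays within $O(\se)$ of the solution of the approximate model on the whole time axis, and that the gas velocity converges strongly. The proof rests on an energy estimate uniform in $\eps$ and on the absorption of the sound waves in the bubble by heat exchange at its wall.
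\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study a gas bubble $\Omega_g(t)=\{|x|<R(t)\}\subset\mathbb R^3$ surrounded by a liquid layer $\Omega_l(t)=\{R(t)<|x|<\bR(t)\}$ of finite volume $V$. All fields are spherically symmetric. Write $\uu$ for the velocity, $T$ for the temperature, $\bD(\uu)$ for the symmetric part of $\nabla\uu$, and $\nn=x/|x|$. In $\Omega_l(t)$ the liquid obeys
\begin{equation}\label{liq}
\begin{cases}
\rho_l(\partial_t\uu+\uu\cdot\nabla\uu)+\nabla p_l=\mu_l\Delta\uu,\qquad \dv\uu=0,\\
c_l(\partial_tT+\uu\cdot\nabla T)=\kappa_l\Delta T+2\eps\mu_l|\bD(\uu)|^2 .
\end{cases}
\end{equation}
In $\Omega_g(t)$ the gas obeys the compressible Navier--Stokes--Fourier system
\begin{equation}\label{gas}
\begin{cases}
\partial_t\rho+\dv(\rho\uu)=0,\qquad p=\rho T,\\
\eps\rho(\partial_t\uu+\uu\cdot\nabla\uu)+\nabla p=\eps\dv\bS(\uu),\\
\cv\rho(\partial_tT+\uu\cdot\nabla T)+p\dv\uu=\kappa\Delta T+\eps\bS(\uu):\nabla\uu,
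\end{cases}
\end{equation}
where $\bS(\uu)=2\mu\big(\bD(\uu)-\frac13(\dv\uu)\mathbf I\big)+\zeta(\dv\uu)\mathbf I$. On the interface $|x|=R(t)$, with subscripts indicating the side,
\begin{equation}\label{int}
\begin{cases}
\uu_g=\uu_l=\dot R\nn,\qquad T_g=T_l,\qquad \eps\kappa\,\partial_rT_g=\kappa_l\partial_rT_l,\\
p-\eps\,\nn\cdot\bS(\uu_g)\nn=p_l-2\mu_l\,\nn\cdot\bD(\uu_l)\nn+2\sigma/R .
\end{cases}
\end{equation}
On the external surface $|x|=\bR(t)$,
\begin{equation}\label{out}
\uu=\dot{\bR}\nn,\qquad T=1,\qquad p_l-2\mu_l\,\nn\cdot\bD(\uu)\nn=2\bar\sigma/\bR+p_e(t).
\end{equation}
The constants $\rho_l,\mu_l,c_l,\kappa_l,\cv,\kappa,\mu,\sigma,\bar\sigma,V$ are positive and $\zeta\ge0$. The external pressure $p_e$ is smooth on $[0,\infty)$, is either identically zero or positive, and equals a constant $p_\infty$ for $t\ge t_e$. It may thus describe an acoustic pulse of any length and height.

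For $p_e\equiv0$, this is the full problem formulated by Hao, Luo and Yang \cite[Section 1]{HLY}, in dimensionless form. We have added the continuity of the heat flux, which is needed to determine the temperature. The units are such that the gas constant and the external temperature equal $1$, and $\int_{\Omega_g}\rho\,dx=4\pi/3$.

The parameter $\eps$ is the ratio of the density of the gas to that of the liquid; it is about $10^{-3}$ for air in water. The kinematic viscosities, thermal diffusivities and specific heats of the two fluids are kept in fixed ratios. In the notation of \cite{HLY}, one replaces $(\rho,\mu,\zeta)$ by $\eps(\rho,\mu,\zeta)$ and $(\mathfrak R,\cv,\rho_lc_l,\kappa_l)$ by $\eps^{-1}(1,\cv,c_l,\kappa_l)$. The Mach number of the gas is of order $\se$.

\subsection*{The approximate model}
Put $\eps=0$. The momentum equation of the gas becomes $p=P(t)$, and the liquid temperature stays equal to $1$ if it is so initially. What remains is a nonlinear heat equation in the bubble coupled to a Rayleigh--Plesset equation; see \eqref{lim}. This is the model of Prosperetti \cite{Pr}, in the form for a bounded liquid studied in \cite{HLY}. The limit is singular, because the full system carries sound waves of frequency $\eps^{-1/2}$ and the model has none.

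Two questions arise. Does the full problem have global solutions describing large oscillations of the bubble? If so, does the approximate model describe them? We answer both affirmatively for small $\eps$.

\subsection*{Main results}
Let $K\ge1$. We call spherically symmetric data $(\rho_0,\uu_0,T_0,R_0)$ \emph{$K$-admissible} if the following holds. The gas has the mass fixed above, $\uu_0\in W^{2,6}(B_{R_0})$, and $T_0$ is of class $W^{2,6}$ in each phase and satisfies the conditions on $T$ in \eqref{int}--\eqref{out}. Moreover, with $p_0=\rho_0T_0$ and norms over $B_{R_0}$ unless otherwise indicated,
\begin{equation}\label{adm}
\begin{gathered}
K^{-1}\le\rho_0,\,T_0,\,R_0\le K,\qquad \nm{T_0-1}_{H^2(\Omega_l(0))}\le K\eps,\\
\nm{\nabla\rho_0}_{L^6}+\nm{\Delta T_0}_{L^2}+\nm{\dv\uu_0}_{L^2}+\se\,\nm{\nabla\dv\uu_0}_{L^2}+\eps^{-1/2}\nm{\nabla p_0}_{L^2}\le K .
\end{gathered}
\end{equation}
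The initial velocity of the liquid is determined by $\dot R(0)\nn=\uu_0|_{|x|=R_0}$. The pressure fluctuations have the size of the Mach number, and $\uu_0$ need not be related to the velocity that the approximate model prescribes. In the usual terminology, the data are ill-prepared.

The equilibrium is $(\rho,\uu,T,R)=(\rho_\dagger,\mathbf 0,1,R_\dagger)$, where $\rho_\dagger=R_\dagger^{-3}=2\sigma/R_\dagger+2\bar\sigma/\bR_\dagger+p_\infty$.

\begin{theorem}\label{t1}
There is $\varpi>0$, depending only on the physical constants and $p_\infty$, with the following property. For every $K\ge1$ there are $\eps_0>0$ and $C$ such that, for $0<\eps\le\eps_0$ and all $K$-admissible data, problem \eqref{liq}--\eqref{out} has a unique global spherically symmetric strong solution. It satisfies $C^{-1}\le\rho,T,R\le C$ and, for all $t\ge0$,
\begin{multline*}
\nm{\rho-\rho_\dagger}_{L^\infty(\Omega_g)}+\nm{\uu}_{H^1(\Omega_g)}+\nm{T-1}_{H^2(\Omega_g)}+|R-R_\dagger|+|\dot R|+|\ddot R|\\
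+\eps^{-1/2}\big(\nm{\nabla p}_{L^2(\Omega_g)}+\nm{T-1}_{L^\infty(\Omega_l)}\big)\le Ce^{-\varpi t}.
\end{multline*}
\end{theorem}

The solution class is specified in Appendix \ref{appA}. To compare two solutions, we label a gas particle by the point $y\in B_1$ on its ray such that the gas mass inside its sphere is $4\pi|y|^3/3$. We write $v=1/\rho$ and $\theta=T$ as functions of $(y,t)$, and we mark solutions of the approximate model by a hat. That model has a global solution for every datum
\begin{equation}\label{limdata}
\hth_0\in H^2(B_1)\ \text{radial},\quad \min\hth_0>0,\quad \hth_0|_{\partial B_1}=1,\quad \hat R(0)=\hat R_0>0,\quad \dot{\hat R}(0)=\hat R_1\in\mathbb R;
\end{equation}
see Proposition \ref{p-lim}.

\begin{theorem}\label{t2}
Fix $K$ and a datum \eqref{limdata}. For a sequence $\eps\to0$, consider $K$-admissible data with
\begin{equation}\label{iota}
\iota_\eps:=\nm{\theta_0-\hth_0}_{L^2(B_1)}+|R_0-\hat R_0|+|\dot R(0)-\hat R_1|\le K\se .
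\end{equation}
Then there is $C$ such that, for all small $\eps$ in the sequence,
\begin{multline*}
\sup_{t\ge0}\Big(\nm{(v-\hv,\theta-\hth)}_{L^2(B_1)}+\nm{p-P}_{H^1(B_1)}+|R-\hat R|+|\dot R-\dot{\hat R}|\\
+\eps^{-1/2}\nm{T-1}_{L^2(\Omega_l)}\Big)\le C\se .
\end{multline*}
Moreover, $\int_0^\infty\nm{\partial_t(v-\hv)}_{L^2(B_1)}^2dt\to0$. In particular, the gas velocity converges strongly in $L^2(0,\infty;L^2(B_1))$.
\end{theorem}

\begin{remark}
The rate $\se$ is optimal, since $\nm{\nabla p_0}_{L^2}$ can be of this order. Steps 1--3 of Section \ref{s4} use neither the sign of $p_e$ nor its eventual constancy. For any smooth $p_e$, for instance a periodic one, the conclusions of Theorem \ref{t2} therefore hold on each compact interval $[0,t_*]$ on which the approximate solution exists.
\end{remark}

\begin{remark}
Spherical symmetry is used throughout. The threshold $\eps_0$ depends on $K$ and is not explicit. The theorems do not cover a collapse so violent that the wall speed is comparable to the speed of sound in the gas.
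\end{remark}

\subsection*{Background and history}
For the approximate model in an unbounded liquid, Biro and Vel\'azquez \cite{BV} proved local well-posedness and Lyapunov stability. Lai and Weinstein proved exponential stability \cite{LW1}, constructed pulsating solutions under small forcing \cite{LW2}, and analyzed linearized asymmetric deformations \cite{LW3}. Hao, Luo and Yang \cite{HLY} proved exponential stability in a bounded liquid. The global results in these papers concern small perturbations, and the model is obtained formally. The full problem enters \cite{LW1,HLY} through its equilibria, and \cite{LW1} lists its well-posedness as an open question. We know of no earlier derivation of the model from the full problem.

Strong solutions of related compressible--incompressible two-phase problems have been constructed for short times or small data; see for example \cite{De,Wa}. For a single heat-conducting gas with constant coefficients and large spherically symmetric data, strong solutions are known away from the origin \cite{Ji}, and weak solutions in a ball \cite{HJ}. Recent large-data regularity theorems that include the origin, such as \cite{CZZ,GH}, rely on density-dependent viscosities.

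The low Mach number limit with heat conduction and large temperature variations was justified by Alazard \cite{Al} in the whole space. In domains with boundaries, Ju and Ou \cite{JO} and Gu, Jiang, Ju and Ou \cite{GJJO} treat well-prepared data. Sun \cite{Su} obtains uniform estimates for ill-prepared data with slip and insulating walls, and Gu and Wang \cite{GW} treat an inviscid gas with a free boundary. These results are local in time. For limits around diffusion waves on unbounded domains, see \cite{HWW,JLM}.

\subsection*{Novelties and structure of the paper}
The proof has three ingredients.
\begin{enumerate}[(i)]
\item We construct a higher-order energy $E$ that obeys a differential inequality with constants independent of $\eps$. It combines time-differentiated estimates for the effective viscous flux, as in Hoff \cite{Ho}, with a cross term of Matsumura--Nishida type \cite{MN}. The inequality is cubic, so for large data it controls $E$ only for a short time.
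\item We compare the full and approximate solutions by a relative energy, in the tradition of \cite{Da,FN}. We compare them at equal mass rather than at equal position. This removes the term that couples the temperature gradient to the difference of the gas velocities, which is not small.
\item Sound waves contribute to $E$ at order one, and the relative energy does not show that they decay. We prove that they do. The wall is nearly isothermal, so the acoustic pressure must vanish there, as must the acoustic velocity. A multiplier identity, of the kind used in control theory \cite{Ko}, carries this information into the bubble. As a result, $E$ returns to the level of the approximate solution in every short time interval, and (i) can be restarted indefinitely.
\end{enumerate}
Damping of sound by boundary layers was proved in other settings, by spectral constructions, in \cite{DGLM,JM}. The principle that a global solution of the limit problem yields global slightly compressible flows is known for barotropic fluids; see \cite{Dan}.

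Section \ref{s2} rewrites both problems in mass coordinates. Section \ref{s3} contains the energy dissipation law and the uniform estimates, and Section \ref{s4} proves the theorems. Appendix \ref{appA} gives the local theory of the full problem, and Appendix \ref{appB} gives the facts that we need about the approximate model.

\section{Spherically symmetric solutions and equilibria}\label{s2}

Let $L^3=1+3V/4\pi$, and set $G=B_1$, $\Lambda=B_L\setminus\overline{B_1}$, $\Omega=B_L$ and $s=|y|$. From now on, integrals are taken with respect to $dy/4\pi=s^2ds$, and over $G$ if no domain is shown. We write $\nm\cdot_q$ for the norm of $L^q(G)$ and $\nm\cdot=\nm\cdot_2$; Sobolev norms are also over $G$. For a radial function or field, $f(1)$ is its scalar value at $s=1$, taken from the gas side.

The ball average $\av f(y)=3\int_0^1f(\tau y)\tau^2d\tau$ is bounded on $W^{k,q}(G)$ for $1<q\le\infty$, by Minkowski's inequality. For a radial function $f$ and a radial field $\mathbf W$,
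\begin{equation}\label{rad}
y\cdot\nabla\av f=3(f-\av f),\qquad \mathbf W=\tfrac13\av{\dv\mathbf W}\,y,\qquad \nm{\mathbf W}_{W^{1,q}}\le C_q\nm{\dv\mathbf W}_q .
\end{equation}

Label the liquid particles by $y\in\Lambda$ through $r^3=R^3+s^3-1$, and set $v=1$ in $\Lambda$. In both phases the particle $y$ is at $\eta(y,t)y$, where $\eta^3=\av v$, and its velocity is $\uu=\eta_ty$. We use the notation
\[
\ww=\eta^2\uu,\quad \bA=\eta^{-2}\uu_t,\quad a=\frac{\eta^4}v,\quad d=\frac{v_t}v,\quad p=\frac\theta v,\quad F=p-\eps\nu d,\quad Z=\int v=\frac{R^3}3,
\]
where $\nu=\frac43\mu+\zeta$. We also put $\cp=\cv+1$ and
\[
(\hc,\hk,\mathcal Q)=\begin{cases}\big(\cv,\ \kappa,\ \eps Q\big),\quad Q=v\big[\frac43\mu(d-3\eta_t/\eta)^2+\zeta d^2\big],&\text{in }G,\\[2pt]
\big(c_l/\eps,\ \kappa_l/\eps,\ Q_l\big),\quad Q_l=12\mu_l\dot Z^2r^{-6},&\text{in }\Lambda.\end{cases}
\]
Since $\bR^3=R^3+L^3-1$, the following are smooth functions of $Z>0$:
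\[
m=\rho_l\Big(\frac1R-\frac1{\bR}\Big),\qquad b=4\mu_l\Big(\frac1{R^3}-\frac1{\bR^3}\Big),\qquad b_\eps=b-\frac{4\eps\mu}{R^3},\qquad \Sigma=\frac{2\sigma}R+\frac{2\bar\sigma}{\bR}.
\]

\begin{proposition}
Problem \eqref{liq}--\eqref{out} is equivalent to
\begin{gather}
v_t=\dv\ww,\qquad \eps\bA+\nabla F=0\quad\text{in }G,\label{mom}\\
\hc\theta_t+1_G\,pv_t=\dv(\hk a\nabla\theta)+\mathcal Q\quad\text{in }\Omega,\qquad \theta|_{s=L}=1,\label{heat}\\
F(1)=m\ddot Z+\tfrac12m'\dot Z^2+b_\eps\dot Z+\Sigma+p_e,\label{RP}
\end{gather}
where $\theta\in H^1(\Omega)$ and \eqref{heat} holds across $s=1$ in the sense of distributions.
\end{proposition}

\begin{proof}
Conservation of mass reads $r^2\partial_sr=vs^2$. Hence $\partial_t$ at fixed $y$ is the material derivative, and
\[
\partial_r=\eta^2v^{-1}\partial_s,\qquad v\dv_x\uu=\dv\ww,\qquad v\Delta_xT=\dv(a\nabla\theta).
\]
A radial field is a gradient, so $\dv_x\bS(\uu)=\nu\nabla_xd$. This gives \eqref{mom} and \eqref{heat}. In the liquid $\uu=\dot Zr^{-2}\nn$, and we integrate the momentum equation from $R$ to $\bR$, as in \cite[Proposition 2.1]{HLY}. Together with $\nn\cdot\bS(\uu_g)\nn=\nu d-4\mu\dot R/R$ at the interface, this gives \eqref{RP}. The steps are reversible.
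\end{proof}

Note that $\ww(1)=\dot Z$. The approximate model is
\begin{equation}\label{lim}
\begin{cases}
\cv\hth_t+P\hv_t=\kappa\dv(\hat a\nabla\hth)\ \text{ in }G,\qquad \hv=\hth/P(t),\qquad \hth(1)=1,\\
P=m(\hZ)\ddot\hZ+\frac12m'(\hZ)\dot\hZ^2+b(\hZ)\dot\hZ+\Sigma(\hZ)+p_e,
\end{cases}
\end{equation}
where $\hat\eta,\hat a,\hat\ww,\hZ$ are formed from $\hv$ as above. In particular $P\hZ=\int\hth$. We set $\hth=1$ in $\Lambda$. Integrating the first equation over balls gives
\begin{equation}\label{what}
\cp P\hat\ww+\tfrac13\cv\dot P\hat\eta^3y=\kappa\hat a\nabla\hth .
\end{equation}

The function $Z(\Sigma(Z)+p_\infty)$ increases from $0$ to $\infty$ and has positive derivative, since $R^2$ and $R^3/\bR$ do. So it takes the value $1/3$ at exactly one point $Z_\dagger$. The equilibrium of both problems is $\theta=1$, $v=v_\dagger=3Z_\dagger$, $p=p_\dagger=1/v_\dagger$. For $p_\infty=0$ it is the one found in \cite[Theorem 1.1]{HLY}.

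\begin{proposition}\label{p-lim}
For every datum \eqref{limdata}, problem \eqref{lim} has a unique global solution with $\hth\in C([0,\infty);H^2)\cap C^1([0,\infty);L^2)$. The functions $\hth,P,\hZ$ are bounded above and away from zero. For each $\tau>0$ they are smooth on $t\ge\tau$, with every derivative bounded there. As $t\to\infty$, they converge to $1,p_\dagger,Z_\dagger$ together with all derivatives. Finally, $\nm{\hth_t}_{H^{7/4}}\in L^1(0,1)$.
\end{proposition}

The proof is in Appendix \ref{appB}.

\section{Energy dissipation and estimates uniform in the density ratio}\label{s3}

The computations in this section are legitimate for $t>0$ by Proposition \ref{p-loc}.

\subsection{Energy dissipation law}
Let $\Phi(x)=x-1-\log x$, and define the free energy
\[
\mathcal F=\int_\Omega\hc\,\Phi(\theta)-\int\log v+\frac\eps2\nm\uu^2+\frac12m\dot Z^2+\sigma R^2+\bar\sigma\bR^2+p_eZ .
\]
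It is the counterpart for the full problem of the energy in \cite{BV,LW1,HLY}.

\begin{proposition}\label{p-free}
We have
\begin{equation}\label{free}
\dot{\mathcal F}+\int_\Omega\Big(\hk a\frac{|\nabla\theta|^2}{\theta^2}+\frac{\mathcal Q}\theta\Big)=\dot p_eZ .
\end{equation}
For $t\ge t_e$, $\mathcal F$ is bounded below by its equilibrium value $\mathcal F_\dagger$.
\end{proposition}

\begin{proof}
Test \eqref{heat} with $1-1/\theta$ and the momentum equation with $\ww$, and use \eqref{RP}. The result is \eqref{free}, because direct integration gives $\int_\Lambda Q_l=b\dot Z^2$ and $\int Q=\nu\int vd^2-4\mu\dot Z^2/R^3$.

By Jensen's inequality, $\mathcal F\ge W(Z):=-\frac13\log(3Z)+\sigma R^2+\bar\sigma\bR^2+p_\infty Z$ for $t\ge t_e$. Since $ZW'=Z(\Sigma+p_\infty)-\frac13$, the minimum of $W$ is $W(Z_\dagger)=\mathcal F_\dagger$.
\end{proof}

\subsection{A higher-order energy}
Define
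\begin{align*}
E&=\eps\nm{\ww_t}^2+\nm{v_t}^2+\int_\Omega\hc\,\theta_t^2+\ddot Z^2+\eps\nm{\nabla d}^2,\\
D&=\eps\nm{v_{tt}}^2+\int_\Omega\hk|\nabla\theta_t|^2+\ddot Z^2+\nm d_{H^1}^2 .
\end{align*}
In this subsection we assume, on some time interval, that
\begin{gather}
N^{-1}\le v,\theta\le N,\qquad |\dot Z|\le N,\tag{B$_N$}\label{B}\\
\eps^{1/4}(1+E^{1/2})+\nm{\nabla p}_3\le\delta\le1 .\tag{S$_\delta$}\label{S}
\end{gather}
Implicit constants, and the constants $c_0>0$ and $C$, depend only on $N$, the physical constants and $p_\infty$. Put $f=|v_t|+|\eta_t|$.

\begin{lemma}\label{l-el}
We have $E\lesssim D$, and
\begin{gather}
\nm f+\nm{\theta_t}+\nm\ww_6+|\dot Z|\lesssim E^{1/2},\qquad \nm f_6+\nm{\theta_t}_{H^1}+\se\nm{\ww_t}_6\lesssim D^{1/2},\label{e1}\\
\se\nm f_3\lesssim\delta,\qquad \se\nm{f^2}\lesssim\delta D^{1/2},\qquad \eps\nm{f^2}\lesssim\delta E^{1/2},\label{e2}\\
\se\nm\bA+\eps^{-1/2}\nm{\nabla p}+\nm{\nabla\theta}_6+\eps^{-1/2}\nm{\nabla\theta}_{L^\infty(\Lambda)}\lesssim E^{1/2},\label{e3}\\
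\se\nm\bA_{H^1}\lesssim\se\nm{v_{tt}}+\delta D^{1/2}.\label{e4}
\end{gather}
For $t\ge t_e$ we also have
\begin{equation}\label{e5}
\nm{\theta-1}_{L^\infty(\Omega)}+|Z-Z_\dagger|+|p(1)-p_\dagger|\lesssim E^{1/2},\qquad 0\le\mathcal F-\mathcal F_\dagger\lesssim E .
\end{equation}
\end{lemma}

\begin{proof}
Since $3\eta^2\eta_t=\av{v_t}$, we have $\nm f_q\lesssim\nm d_q$. Then \eqref{e1} and $E\lesssim D$ follow from \eqref{rad}, the Sobolev inequality, and the Poincar\'e inequality for $\theta_t$, which vanishes at $s=L$. Next, $\se\nm f_6\lesssim E^{1/2}$, so $\se\nm f_3\lesssim\eps^{1/4}E^{1/2}\le\delta$. The rest of \eqref{e2} follows from $\nm{f^2}\le\nm f_3\nm f_6$.

Write $\bA=h\ww_t+\bg$, with $h=\eta^{-4}$ and $\bg=-2\eta^{-3}\eta_t^2y$. By \eqref{rad}, $y\cdot\nabla\eta=(v-\eta^3)/\eta^2$. This is bounded, and its time derivative is $O(f)$. Also $\ww_t=\frac13\av{v_{tt}}y$. Therefore, pointwise in $G$,
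\begin{equation}\label{pw}
\begin{gathered}
|\bg|\lesssim|\ww|f,\qquad |\bg_t|\lesssim f|\ww_t|+|\ww|f^2,\qquad Q\lesssim f^2,\\
|\dv\bA|\lesssim|v_{tt}|+|\av{v_{tt}}|+f^2,\qquad |Q_t|\lesssim f\big(|v_{tt}|+|\av{v_{tt}}|+f^2\big).
\end{gathered}
\end{equation}
This gives \eqref{e4} and $\se\nm\bg\lesssim\delta E^{1/2}$. The bounds for $\bA$ and for $\nabla p=\eps\nu\nabla d-\eps\bA$ in \eqref{e3} follow.

By \eqref{heat}, \eqref{e2} and \eqref{rad}, $\nm{a\nabla\theta}_{H^1}\lesssim E^{1/2}$. This bounds $\nabla\theta$ in $L^6(G)$ and at $s=1$. Integrating \eqref{heat} outwards from $s=1$ gives
\[
\nm{\nabla\theta}_{L^\infty(\Lambda)}\lesssim\eps E^{1/2}+\nm{\theta_t}_{L^2(\Lambda)}+\eps\dot Z^2\lesssim(\eps E)^{1/2}.
\]
This proves \eqref{e3}, and the first bound in \eqref{e5}.

Let $t\ge t_e$. By \eqref{RP} and the trace inequality, $p(1)=\Sigma+p_\infty+O(E^{1/2})$. By \eqref{e3},
\[
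p(1)Z=\int pv+O(E^{1/2})=\int\theta+O(E^{1/2})=\tfrac13+O(E^{1/2}).
\]
Since $Z(\Sigma+p_\infty)$ has positive derivative, $|Z-Z_\dagger|+|p(1)-p_\dagger|\lesssim E^{1/2}$. Hence $\nm{v-v_\dagger}\lesssim E^{1/2}$. The linear terms in the Taylor expansion of $\mathcal F$ at the equilibrium cancel, so $\mathcal F-\mathcal F_\dagger\lesssim E$.
\end{proof}

\begin{proposition}\label{p-E}
There is $\delta=\delta(N)>0$ such that, under \eqref{B} and \eqref{S}, a functional $\mathcal E$ with $c_0E\le\mathcal E\le CE$ satisfies
\begin{equation}\label{main}
\dot{\mathcal E}+c_0D\le C\big(\dot Z^2+\dot p_e^2+E^3\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal R=\delta D+(ED)^{3/4}+E^{3/2}D^{1/2}$. By \eqref{e1},
\[
\nm f_3+\nm{\theta_t}_3\lesssim(ED)^{1/4},\qquad E^{3/2}\lesssim ED^{1/2}\lesssim\mathcal R .
\]

\emph{The differentiated momentum equation.} Test $\eps\bA_t+\nabla F_t=0$ with $\ww_t$. Since $F_t=\theta_t/v-\theta v_t/v^2-\eps\nu(v_{tt}/v-d^2)$, we get
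\begin{multline}\label{I1}
\frac12\frac d{dt}\int\Big(\eps h|\ww_t|^2+\frac{\theta v_t^2}{v^2}\Big)+\eps\nu\int\frac{v_{tt}^2}v+F_t(1)\ddot Z-\int\frac{\theta_tv_{tt}}v\\
=-\eps\int\Big(\frac{h_t}2|\ww_t|^2+\bg_t\cdot\ww_t\Big)+\frac12\int\Big(\frac\theta{v^2}\Big)_tv_t^2+\eps\nu\int d^2v_{tt}.
\end{multline}
By \eqref{pw}, the right side is at most a constant times
\[
\eps\nm f_3\nm{\ww_t}\nm{\ww_t}_6+\eps\nm\ww_6\nm f_3^2\nm{\ww_t}_6+(\nm f_3+\nm{\theta_t}_3)^3+\eps\nm{f^2}\nm{v_{tt}} .
\]
By \eqref{e1} and \eqref{e2}, the first three terms are $O((ED)^{3/4})$ and the last is $O(\delta D)$. Differentiating \eqref{RP} gives
\begin{equation}\label{I2}
F_t(1)\ddot Z=\frac12\frac d{dt}(m\ddot Z^2)+b_\eps\ddot Z^2+O\big((|\dot Z|+|\dot p_e|)|\ddot Z|+E^{3/2}\big),
\end{equation}
and $b_\eps\ge c_0$ if $\delta$ is small.

\emph{The differentiated heat equation.} Differentiate \eqref{heat} in $t$ and test with $\theta_t/\theta\in H^1_0(\Omega)$:
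\begin{multline}\label{I3}
\frac12\frac d{dt}\int_\Omega\frac{\hc\,\theta_t^2}\theta+\int_\Omega\frac{\hk a|\nabla\theta_t|^2}\theta+\int\frac{\theta_tv_{tt}}v
=-\int_\Omega\frac{\hc\,\theta_t^3}{2\theta^2}-\int\frac{p_tv_t\theta_t}\theta+\int_\Omega\frac{\mathcal Q_t\theta_t}\theta\\
+\int_\Omega\hk\Big[\Big(\frac{a\theta_t}{\theta^2}-\frac{a_t}\theta\Big)\nabla\theta\cdot\nabla\theta_t+\frac{a_t\theta_t}{\theta^2}|\nabla\theta|^2\Big].
\end{multline}
In $G$ we have $|a_t|\lesssim f$. The contribution of $G$ to the right side is at most a constant times
\[
(ED)^{3/4}+\eps\nm f_3\big(\nm{v_{tt}}+\nm{f^2}\big)\nm{\theta_t}_6+(ED)^{1/4}\nm{\nabla\theta}_6D^{1/2}+(ED)^{1/2}\nm{\nabla\theta}_6^2,
\]
which is $O(\mathcal R)$. In $\Lambda$ we have the pointwise bounds
\[
|a_t|\lesssim E^{1/2},\qquad |\partial_tQ_l|\lesssim E,\qquad |\nabla\theta|\lesssim(\eps E)^{1/2},\qquad |\theta_t|\lesssim(\eps D)^{1/2},
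\]
as well as $\nm{\theta_t}_{L^2(\Lambda)}^2\lesssim\eps E$ and $\nm{\nabla\theta_t}_{L^2(\Lambda)}^2\lesssim\eps D$. So the contribution of $\Lambda$ is $O(ED^{1/2})$.

When \eqref{I1} and \eqref{I3} are added, the terms $\int\theta_tv_{tt}/v$ cancel. Set
\[
E_1=\frac12\int\Big(\eps h|\ww_t|^2+\frac{\theta v_t^2}{v^2}\Big)+\frac12\int_\Omega\frac{\hc\,\theta_t^2}\theta+\frac12m\ddot Z^2,\qquad D_1=D-\nm d_{H^1}^2 .
\]
With \eqref{I2}, we obtain
\begin{equation}\label{E1}
\dot E_1+c_0D_1\lesssim\dot Z^2+\dot p_e^2+\mathcal R .
\end{equation}

\emph{Dissipation of $\nabla d$.} We have $p_t=p\pi$ with $\pi=\theta_t/\theta-d$. So the differentiated momentum equation can also be written
\[
\eps\nu\nabla d_t+p\nabla d=\eps\bA_t+\pi\nabla p+p\nabla(\theta_t/\theta).
\]
Test with $\nabla d$, and integrate the term with $\bA_t$ by parts in time and then in space:
\begin{multline*}
\frac d{dt}\Big(\frac{\eps\nu}2\nm{\nabla d}^2-\eps\int\bA\cdot\nabla d\Big)+\int p|\nabla d|^2\\
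=\eps\int d_t\dv\bA-\eps\bA(1)d_t(1)+\int\big(\pi\nabla p+p\nabla(\theta_t/\theta)\big)\cdot\nabla d .
\end{multline*}
By \eqref{e2} and \eqref{e4}, the first term on the right is $O(D_1+\delta D)$. Since $\nm\pi_6\nm{\nabla p}_3\lesssim\delta D^{1/2}$, the last is $O(D_1^{1/2}D^{1/2}+\mathcal R)$.

The boundary term equals $\nu^{-1}\bA(1)(F_t(1)-p_t(1))$. Here $\bA(1)=\ddot R/R^2=O(|\dot Z|+|\ddot Z|)$, and $|p_t(1)|\lesssim D^{1/2}$ by the trace inequality. Equation \eqref{RP} has the form $F(1)=R^4m\bA(1)+\beta(Z,\dot Z)+p_e$, with $\beta$ smooth uniformly in $\eps$. Hence
\[
\bA(1)F_t(1)=\frac12\frac d{dt}\big(R^4m\bA(1)^2\big)+O(\dot Z^2+\ddot Z^2+\dot p_e^2).
\]
Because $\int vd=\dot Z$, we have $D\lesssim D_1+\nm{\nabla d}^2+\dot Z^2$. By Young's inequality, the functional
\[
E_2=\frac{\eps\nu}2\nm{\nabla d}^2-\eps\int\bA\cdot\nabla d-\frac{R^4m}{2\nu}\bA(1)^2
\]
therefore satisfies
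\begin{equation}\label{E2}
\dot E_2+c_0D\lesssim D_1+\dot Z^2+\dot p_e^2+\mathcal R .
\end{equation}

Put $\mathcal E=ME_1+E_2$. Recall that $\se\nm\bA\lesssim E_1^{1/2}+\delta E^{1/2}$ and $\bA(1)^2\lesssim E_1$. If $M$ is large and then $\delta$ is small, $\mathcal E$ is comparable to $E$. Moreover, \eqref{E1}, \eqref{E2} and Young's inequality give \eqref{main}.
\end{proof}

The next lemma will recover the assumption on $\nabla p$ in \eqref{S}.

\begin{lemma}\label{l-grad}
If \eqref{B} and \eqref{S} hold on $[t_0,t]$, then
\[
\nm{\nabla v(t)}_6^2+\nm{\nabla p(t)}_6^2\lesssim\Gamma:=\nm{\nabla v(t_0)}_6^2+\sup_{[t_0,t]}E+\int_{t_0}^tD .
\]
Consequently $\nm{\nabla p}_3\lesssim(\eps E\Gamma)^{1/4}$ and $\nm{p-p(1)}_\infty\lesssim(\eps E)^{1/8}\Gamma^{3/8}$ at time $t$.
\end{lemma}

\begin{proof}
The field $\xi=\nabla\log v$ satisfies $\xi_t=\nabla d$ and $\nabla p=\nabla\theta/v-p\xi$. So \eqref{mom} reads
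\[
\eps\nu\xi_t+p\xi=\nabla\theta/v+\eps\bA .
\]
Hence $\eps\partial_t|\xi|^2+c_0|\xi|^2\lesssim|\nabla\theta|^2+\eps^2|\bA|^2$ pointwise. Integrate this inequality, take $L^3$ norms, and use \eqref{e3} and \eqref{e4}:
\[
\nm{\xi(t)}_6^2\le\nm{\xi(t_0)}_6^2+C\int_{t_0}^t\eps^{-1}e^{-c_0(t-\tau)/\eps}\big(E+\eps D\big)\,d\tau\lesssim\Gamma .
\]
The last two bounds follow by interpolation with $\nm{\nabla p}\lesssim(\eps E)^{1/2}$, using $W^{1,4}\subset L^\infty$.
\end{proof}

\section{Global existence, exponential stability and convergence}\label{s4}

We first record that $K$-admissible data satisfy, for $\eps\le1$,
\begin{equation}\label{init}
E(0)+\nm{\nabla v_0}_6+\nm{\theta_0}_{H^2}+\eps^{-1/2}\nm{\nabla p_0}+\eps^{-1/4}\nm{\nabla p_0}_3\le C(K).
\end{equation}
Indeed, the change of variables is bi-Lipschitz with constants depending on $K$. The values of $\bA$, $\theta_t$ and $\ddot Z$ at $t=0$ are read from \eqref{mom}--\eqref{RP} and bounded by \eqref{adm}, \eqref{rad} and \eqref{pw}. The bound for $\theta_0$ follows from $a\nabla\theta_0\in H^1$ and $a\in W^{1,6}$, and the last bound follows by interpolation.

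In Steps 1--4 we fix a solution of \eqref{lim}, a sequence $\eps\to0$, and $K$-admissible data. Instead of \eqref{iota} we assume only that $\iota_\eps\to0$. Set
\[
\hat E=\nm{\hv_t}^2+\cv\nm{\hth_t}^2+\ddot\hZ^2 .
\]
By Proposition \ref{p-lim}, $\hat E$ is bounded and tends to zero as $t\to\infty$. Fix $N\ge4$ so large that the approximate solution satisfies (B$_{N/2}$) for all times, and let $\delta=\delta(N)$.

In Steps 1 and 2 we assume that, on intervals $[0,t_\eps)\subset[0,t_*]$,
\begin{equation}\label{boot}
\text{\eqref{B} and \eqref{S} hold},\qquad \sup\big(E+\nm{\nabla v}_6\big)+\int_0^{t_\eps}D\,dt\le K',
\end{equation}
with $t_*$ and $K'$ independent of $\eps$. Constants may now depend on $K$, $K'$ and the approximate solution.

\step{1} \emph{The relative energy.} Put $\lambda=\log(\theta/\hth)$, $\bU=\ww-\hat\ww$, $z=Z-\hZ$, and
\begin{gather*}
H=\int_\Omega\hc\,\hth\,\Phi\Big(\frac\theta\hth\Big)+\int\hth\,\Phi\Big(\frac v\hv\Big)+\frac12m(Z)\dot z^2,\qquad
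\Pi=\int_{\hZ}^Z\big(\Sigma(x)-\Sigma(\hZ)\big)dx,\\
\mathcal G=\frac12\nm\uu^2-\int\eta^{-2}\uu\cdot\hat\ww,\qquad \omega=E^{1/2}+\nm{\hth_t}_{H^{7/4}}+|\dot\hZ|+|\ddot\hZ| .
\end{gather*}
The functional $\mathcal G$ is bounded, and $H$ is comparable to
\[
\nm{\theta-\hth}^2+\nm{v-\hv}^2+\eps^{-1}\nm{\theta-1}_{L^2(\Lambda)}^2+\dot z^2 .
\]
In particular $z^2\lesssim H$. Since $p_0=p_0(1)+O(\se)$ in $L^2$ and $\int p_0v_0=\int\theta_0$, we have $p_0(1)=P(0)+O(\iota_\eps+\se)$. Hence $H(0)\lesssim\iota_\eps^2+\eps$.

\begin{lemma}\label{l-rel}
Under \eqref{boot}, with constants independent of $t_*$,
\begin{equation}\label{rel}
\frac d{dt}\big(H+\Pi+\eps\mathcal G\big)+c_0\int_\Omega\hk|\nabla\lambda|^2\le C\omega(H+\eps).
\end{equation}
Consequently,
\begin{equation}\label{relT}
\sup_{[0,t_\eps)}H+\int_0^{t_\eps}\!\!\int_\Omega\hk|\nabla\lambda|^2\le C(t_*)(\iota_\eps^2+\eps).
\end{equation}
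\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{om}
\nm{\hth_t}_\infty+\nm{\hv_t}_\infty+\nm{\nabla\hth}_\infty^2+\nm{\hat\ww_t}\lesssim\omega .
\end{equation}
Indeed, $P\hZ=\int\hth$ gives $|\dot P|\lesssim\nm{\hth_t}+|\dot\hZ|$, which bounds the first two terms. By \eqref{lim} and \eqref{rad}, $\nm{\nabla\hth}_\infty\lesssim\nm{\hth_t}_4+|\dot P|$, and $\nm{\hth_t}_4^2\le\nm{\hth_t}\nm{\hth_t}_\infty\lesssim\omega$. Finally, differentiate \eqref{what} in $t$. Evaluation at $s=1$ gives $|\ddot P|\lesssim\omega$, and then $\nm{\hat\ww_t}\lesssim\omega$.

Let $H_0$ be the sum of the two integrals in $H$, and let $\chi=1-\hth/\theta\in H_0^1(\Omega)$. Then
\[
\dot H_0=\int_\Omega\hc\,\theta_t\chi-\int\cv\hth_t\lambda+\int\hth\Big(\frac1\hv-\frac1v\Big)v_t-\int P\Big(\frac v\hv-1\Big)\hv_t+\int\hth_t\Phi\Big(\frac v\hv\Big).
\]
We express the first term by testing \eqref{heat} with $\chi$, and the second by testing \eqref{lim} with $\lambda$. We use the identities
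\begin{gather*}
\hth(1/\hv-1/v)-p\chi=P-p,\qquad \nabla\theta\cdot\nabla\chi=\hth|\nabla\lambda|^2+\nabla\hth\cdot\nabla\lambda,\\
P(\lambda-v/\hv+1)=p-P+O\big(|\theta-\hth|^2+|v-\hv|^2\big).
\end{gather*}
Together with \eqref{om}, they give
\begin{multline*}
\dot H_0+\int(p-P)\dv\bU+\int_\Omega\hk a\hth|\nabla\lambda|^2\\
=-\kappa\int(a-\hat a)\nabla\hth\cdot\nabla\lambda-\kappa(\hat a\nabla\hth)(1)\lambda(1)+\int_\Omega\mathcal Q\chi+O(\omega H).
\end{multline*}
Let $J^2=\int_\Omega\hk|\nabla\lambda|^2$. We have $\nm{a-\hat a}\lesssim H^{1/2}$, and $|\lambda|+|\chi|\lesssim\se J$ on $\overline\Lambda$. Also $\eps\int Q|\chi|\lesssim\eps E$ and $Q_l\lesssim E$. So the right side is at most $C(\omega(H+\eps))^{1/2}J+C\omega(H+\eps)$.

By \eqref{mom},
\[
\int(p-P)\dv\bU=(F(1)-P)\dot z+\eps\int\bA\cdot\bU+\eps\nu\int d\dv\bU .
\]
The last term is $O(\eps\omega)$. For the middle one,
\[
\int\bA\cdot\bU=\dot{\mathcal G}+\int\uu\cdot(\eta^{-2}\hat\ww)_t=\dot{\mathcal G}+O(\omega),
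\]
since the last integral is bounded by a constant times $\nm\uu\nm{\hat\ww_t}+\nm\uu_4\nm{\eta_t}\nm{\hat\ww}_4$. Finally, subtract the two Rayleigh--Plesset equations and use $\dot\Pi=(\Sigma(Z)-\Sigma(\hZ))\dot z+O(|\dot\hZ|z^2)$. This gives
\[
(F(1)-P)\dot z=\frac d{dt}\Big(\frac12m(Z)\dot z^2+\Pi\Big)+b(Z)\dot z^2+O\big(\omega(H+\eps)\big),
\]
and \eqref{rel} follows. Since $|\dot\Pi|\lesssim H$ and $\omega$ is integrable on $(0,t_\eps)$ uniformly in $\eps$, Gronwall's inequality gives \eqref{relT}.
\end{proof}

The differences $v-\hv$ and $\theta-\hth$ are bounded in $W^{1,6}(G)$, and $|\theta-1|\lesssim\se$ in $\Lambda$. So \eqref{relT} and interpolation yield
\begin{equation}\label{unif}
\sup_{[0,t_\eps)}\big(\nm{v-\hv}_\infty+\nm{\theta-\hth}_{L^\infty(\Omega)}+\nm{p-P}_\infty+|z|+|\dot z|\big)\to0 .
\end{equation}

\step{2} \emph{Absorption of the sound waves.} The relative energy says nothing about $\bU$, which is of order one at $t=0$.

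\begin{lemma}\label{l-ac}
Under \eqref{boot},
\[
\int_0^{t_\eps}\big(\nm{v_t-\hv_t}^2+|E-\hat E|\big)dt\to0\qquad\text{as }\eps\to0 .
\]
\end{lemma}

\begin{proof}
The integrand is bounded, so it is enough to work on $I=(\tau,t_\eps)$ for a fixed $\tau>0$. There the approximate solution is smooth with bounded derivatives. We write $L^2X$ for $L^2(I;X)$, and $o(1)$ for a quantity that tends to zero in $L^2L^2$.

We shall use Ehrling's inequality. For every $\vartheta>0$ and every radial $\varphi\in H^1(G)$,
\[
\nm\varphi+|\varphi(1)|\le\vartheta\nm\varphi_{H^1}+C_\vartheta\nm\varphi_{H^{-1}},
\]
and likewise for radial fields and on $\Lambda$. It has the following consequence.
\begin{equation}\label{ehr}
\parbox{0.82\textwidth}{A sequence that is bounded in $L^2H^1$ and tends to zero in $L^2H^{-1}$ tends to zero in $L^2L^2$, and its trace at $s=1$ tends to zero in $L^2(I)$.}
\end{equation}

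\emph{The pressure at the wall.} Consider the heating rates
\[
\phi=\cv\theta_t+\theta d=\kappa\dv(a\nabla\theta)+\eps Q,\qquad \hat\phi=\cv\hth_t+P\hv_t=\kappa\dv(\hat a\nabla\hth).
\]
By \eqref{boot} and \eqref{e3}, $\phi$ is bounded in $L^2H^1$. By \eqref{relT} and \eqref{unif}, $a\nabla\theta-\hat a\nabla\hth=o(1)$. By \eqref{e2}, $\eps Q=o(1)$. So \eqref{ehr} gives
\begin{equation}\label{phi}
\phi-\hat\phi=o(1),\qquad \phi(1)-\hat\phi(1)\to0\ \text{ in }L^2(I).
\end{equation}
In the liquid, $\eps^{-1/2}\theta_t$ is bounded in $L^2H^1(\Lambda)$, and $\eps^{-1/2}\nabla\theta\to0$ in $L^2L^2(\Lambda)$ by \eqref{relT}. So \eqref{heat} and \eqref{ehr} give
\begin{equation}\label{liqt}
\eps^{-1/2}\theta_t\to0\ \text{ in }L^2L^2(\Lambda),\qquad \theta_t(1)\to0\ \text{ in }L^2(I).
\end{equation}
The gas law gives $\phi=\cp\theta_t-vp_t$ and $\hat\phi=\cp\hth_t-\hv\dot P$, and $\hth_t(1)=0$. From \eqref{phi}, \eqref{liqt} and \eqref{unif} we conclude that
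\begin{equation}\label{wall}
p_t(1)-\dot P\to0\quad\text{in }L^2(I).
\end{equation}

\emph{The acoustic system.} Let $q=(p-p(1))/\se$, and write $\bU=Uy/s$. Both $q$ and $\bU$ are bounded in $L^\infty(I;H^1)$. Put $\hat h=\hat\eta^{-4}$ and $\hat k=\cv\hv/(\cp P)$.

The gas law also gives $v_t=(\phi-\cv vp_t)/(\cp p)$, and likewise for $\hv_t$. The functions $\phi$ and $p_t$ are bounded in $L^2L^2$. So \eqref{unif} and \eqref{phi} give $\dv\bU=-\hat k(p_t-\dot P)+o(1)$. By \eqref{wall}, we may replace $\dot P$ here by $p_t(1)$.

The momentum equation reads $\se\bA+\nabla q=\se\nu\nabla d=o(1)$. Moreover $\se\bA=\se\hat h\bU_t+o(1)$. Indeed, $\se\ww_t$ is bounded in $L^2L^2$, $h-\hat h\to0$ uniformly, and $\bg$ and $\hat\ww_t$ are bounded in $L^2L^2$. Altogether,
\begin{equation}\label{ac}
\se\,\hat hU_t+q_s=o(1),\qquad \se\,\hat kq_t+U_s+\frac2sU=o(1),
\end{equation}
with the \emph{two} boundary conditions $q(1)=0$ and $U(1)=\dot z\to0$.

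Multiply the first equation in \eqref{ac} by $s^n\hat kq$ and the second by $s^n\hat hU$. Add them and integrate over $I\times G$. The time derivatives combine into $\se\int_I\int s^n\hat h\hat k(qU)_t$, which is $O(\se)$ after an integration by parts in $t$. Integrating the other terms by parts in $s$, we find
\[
\int_I\int s^{n-1}\Big[\big((n+2)\hat k+s\hat k_s\big)q^2+\big((n-2)\hat h+s\hat h_s\big)U^2\Big]dt-\int_I\hat h(1)\dot z^2\,dt\to0 .
\]
For a fixed large $n$, both coefficients are at least $1$. Hence $\int_I\int s^{n-1}(q^2+U^2)\to0$. Since $q$ and $U$ are bounded in $L^\infty(I;L^6)$, the weight can be removed, and $q=o(1)$, $\bU=o(1)$.

\emph{Conclusion.} The function $v_t-\hv_t=\dv\bU$ is bounded in $L^2H^1$, because $\nabla v_t=v\nabla d+d\nabla v$. The field $\se\bA=-\nabla q+o(1)$ is bounded in $L^2H^1$ by \eqref{e4}. By \eqref{ehr}, both are $o(1)$. Hence $\se\ww_t=o(1)$, and $\theta_t-\hth_t=o(1)$ by \eqref{phi}. Next, $F(1)-P\to0$ in $L^2(I)$, so $\ddot z\to0$ in $L^2(I)$ by \eqref{RP}. Finally, $\se\nabla d=o(1)$. Together with \eqref{liqt}, this accounts for every term of $E$.
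\end{proof}

\step{3} \emph{Existence on bounded time intervals.} Choose $A_0$ with $E(0)\le A_0$ for all $\eps$ and $\hat E\le A_0$ for all $t$. By \eqref{main}, $\dot{\mathcal E}\le C(1+\mathcal E^3)$. So there are $\tau_0>0$ and $K_1\ge A_0+1$, independent of $\eps$, such that
\begin{equation}\label{short}
E(t_0)\le A_0+1\quad\Longrightarrow\quad E\le K_1\ \text{ on }[t_0,t_0+\tau_0],
\end{equation}
as long as the solution exists and satisfies \eqref{B} and \eqref{S}.

Fix any $t_*>0$. Let $t_\eps$ be the supremum of the times $t\le t_*$ such that the solution exists on $[0,t]$ and satisfies there
\begin{equation}\label{boot2}
\text{\eqref{B}},\qquad E\le K_1+1,\qquad \nm{\nabla p}_3\le\delta/2 .
\end{equation}
For small $\eps$, these conditions hold strictly at $t=0$, by \eqref{init} and interpolation as in \eqref{unif}. So $t_\eps>0$. For small $\eps$ they also imply \eqref{S}. Then \eqref{main} bounds $\int_0^{t_\eps}D$, and Lemma \ref{l-grad} bounds $\nm{\nabla v}_6$, independently of $\eps$. Thus \eqref{boot} holds.

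We now improve each condition in \eqref{boot2} for small $\eps$.
\begin{itemize}
\item By \eqref{unif}, (B$_{3N/4}$) holds.
\item By Lemma \ref{l-grad}, $\nm{\nabla p}_3\le C\eps^{1/4}$.
\item By Lemma \ref{l-ac}, $\int_0^{t_\eps}|E-\hat E|\,dt<\tau_0$. So every subinterval of $[0,t_\eps)$ of length $\tau_0$ contains a time at which $E\le A_0+1$. The time $t=0$ has this property too. By \eqref{short}, $E\le K_1$ on $[0,t_\eps)$.
\end{itemize}
By Proposition \ref{p-loc}, the solution continues beyond $t_\eps$. By continuity, $t_\eps=t_*$. So for each $t_*$ and all small $\eps$, the solution exists on $[0,t_*]$, and \eqref{boot}, \eqref{relT}, \eqref{unif} and Lemma \ref{l-ac} hold there.

\step{4} \emph{Large times.} Let $N_\dagger=4\max(v_\dagger,1/v_\dagger)$ and $\delta_\dagger=\delta(N_\dagger)$. Constants marked with $\dagger$ depend only on the physical constants and $p_\infty$.

Suppose that $t\ge t_e$, and that (B$_{N_\dagger}$) and (S$_{\delta_\dagger}$) hold. By \eqref{free}, $\dot{\mathcal F}\le-b\dot Z^2/N_\dagger$. By \eqref{main} and \eqref{e5}, for a large $M_\dagger$ the functional $\mathcal L=\mathcal E+M_\dagger(\mathcal F-\mathcal F_\dagger)$ is comparable to $E$, and
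\[
\dot{\mathcal L}+2c_\dagger D\le C_\dagger E^3 .
\]
Since $E\lesssim D$, there is $\vartheta_\dagger>0$ such that
\begin{equation}\label{lyap}
\dot{\mathcal L}+c_\dagger D\le0\qquad\text{as long as }E\le\vartheta_\dagger .
\end{equation}

Let $\vartheta>0$ be small. Choose $t_*>t_e+1$ so that, on $[t_*-1,t_*]$, the approximate solution satisfies (B$_{N_\dagger/2}$) and $\hat E\le\vartheta/2$. By Step 3, for small $\eps$ there is $t_1\in[t_*-1,t_*]$ at which $E\le\vartheta$, and at which (B$_{N_\dagger}$) and (S$_{\delta_\dagger}$) hold strictly.

For $t\ge t_1$, as long as these two conditions and $E\le\vartheta_\dagger$ persist, \eqref{lyap} gives
\[
E(t)\le C_\dagger\vartheta e^{-\varpi_\dagger(t-t_1)},\qquad \int_{t_1}^tD\le C_\dagger\vartheta .
\]
Lemma \ref{l-grad} then bounds $\nm{\nabla v}_6$ by a constant $C$ independent of $\eps$ and $t$. Together with \eqref{e5}, it gives
\[
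\nm{\nabla p}_3\le C\eps^{1/4},\qquad \nm{\theta-1}_{L^\infty(\Omega)}+\nm{v-v_\dagger}_\infty+|\dot Z|\le C_\dagger E^{1/2}+C(\eps E)^{1/8}.
\]
If $\vartheta$ is small and then $\eps$ is small, all three conditions are strictly improved. By Proposition \ref{p-loc}, the solution is global.

We have proved that there is $C$ such that, for all small $\eps$ in the sequence, the solution is global and
\begin{equation}\label{glob}
\begin{gathered}
\text{(B$_C$) holds},\qquad \sup_{t\ge0}\big(\nm{\nabla v}_6+\eps^{-1/4}\nm{\nabla p}_3\big)+\int_0^\infty D\,dt\le C,\\
E(t)+|Z-Z_\dagger|^2+\nm{v-v_\dagger}_\infty^8\le Ce^{-\varpi_\dagger t}\quad\text{for }t\ge0 .
\end{gathered}
\end{equation}

\step{5} \emph{Proof of Theorem \ref{t1}.} We claim that for each $K$ there are $\eps_0$ and $C$ such that \eqref{glob} holds for all $\eps\le\eps_0$ and all $K$-admissible data.

If not, there are $\eps_n\le1/n$ and $K$-admissible data for which the solution is not global or violates \eqref{glob} with $C=n$. By \eqref{init} and \eqref{adm}, along a subsequence $\theta_0$ converges weakly in $H^2(G)$ and uniformly, and $R_0$ and $\dot R(0)$ converge. Since $\theta_0(1)=1+O(\eps)$, the limit is a datum \eqref{limdata}. Thus $\iota_{\eps_n}\to0$, and Step 4 gives a contradiction. This proves the claim.

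It remains to return to the variable $x$. By \eqref{rad}, \eqref{e2}, \eqref{e3} and the heat equation,
\[
\nm\uu_{H^1(\Omega_g)}+\nm{T-1}_{H^2(\Omega_g)}\lesssim\nm{\dv_x\uu}_{L^2(\Omega_g)}+\nm{\Delta_xT}_{L^2(\Omega_g)}+|\theta(1)-1|\lesssim E^{1/2}.
\]
The remaining terms are controlled by \eqref{e3} and \eqref{glob}. The theorem follows with $\varpi=\varpi_\dagger/8$. \qed

\step{6} \emph{Proof of Theorem \ref{t2}.} By \eqref{glob}, hypothesis \eqref{boot} holds on $[0,\infty)$ for small $\eps$, after enlarging $N$. Lemma \ref{l-ac} then gives $\hat E\le Ce^{-\varpi_\dagger t}$. For $t\ge1$ we have
\[
\nm{\hth_t}_{H^{7/4}}\lesssim\nm{\hth_t}^{1/8}\nm{\hth_t}_{H^2}^{7/8}\lesssim\hat E^{1/16}.
\]
Hence $\int_0^\infty\omega\,dt\le C$, uniformly in $\eps$.

We claim that there is $t_2$, independent of $\eps$, such that $H+\Pi$ is comparable to $H$ for $t\ge t_2$. As $t\to\infty$, both solutions converge uniformly to the equilibrium, and this convergence is uniform in $\eps$. We have $z^2\le\frac13\nm{v-\hv}^2$ and $3/v_\dagger^2=p_\dagger/Z_\dagger$. So, as $t\to\infty$,
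\[
\int\hth\,\Phi(v/\hv)\ge\Big(\frac{p_\dagger}{2Z_\dagger}-o(1)\Big)z^2,\qquad \Pi=\Big(\frac{\Sigma'(Z_\dagger)}2+o(1)\Big)z^2 .
\]
The number $p_\dagger+Z_\dagger\Sigma'(Z_\dagger)$ is the derivative of $Z(\Sigma+p_\infty)$ at $Z_\dagger$, so it is positive. This proves the claim.

By \eqref{relT} and \eqref{iota}, $H\le C\eps$ on $[0,t_2]$. For $t\ge t_2$ and a large $C_1$, the quantity $Y=H+\Pi+\eps\mathcal G+C_1\eps$ is comparable to $H+\eps$. By \eqref{rel}, $\dot Y\le C\omega Y$. Therefore $\sup_{t\ge0}H\le C\eps$. Together with $\nm{\nabla p}\le C\se$, this is the first assertion.

The convergence of $\int_0^\infty\nm{v_t-\hv_t}^2dt$ follows from Lemma \ref{l-ac} on bounded intervals and from the exponential decay of $E$ and $\hat E$. The convergence of $\uu=\eta^{-2}\ww$ then follows from \eqref{rad} and \eqref{unif}. \qed

\appendix
\section{Well-posedness of the full problem}\label{appA}

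We use the following result on quasilinear parabolic equations; see \cite{CL} and \cite[Sections 5.1 and 5.2]{PS}.

\begin{theorem}\label{t-abs}
Let $X_1\subset X_0$ be densely embedded Banach spaces, let $1<q<\infty$, and let $O$ be open in $X_\gamma=(X_0,X_1)_{1-1/q,q}$. Let $(\mathcal A,\mathcal N):O\to\mathcal L(X_1,X_0)\times X_0$ be smooth, and suppose that each $\mathcal A(\Psi)$ has maximal $L^q$-regularity on bounded intervals. For $\Psi_0\in O$, the problem
\[
\dot\Psi+\mathcal A(\Psi)\Psi=\mathcal N(\Psi),\qquad \Psi(0)=\Psi_0,
\]
has a unique maximal solution in $W^{1,q}_{\rm loc}([0,t_+);X_0)\cap L^q_{\rm loc}([0,t_+);X_1)$. For every $k$, the function $t^k\partial_t^k\Psi$ belongs to the same class. If $t_+<\infty$, then $\Psi(t)$ has no limit in $O$ as $t\to t_+$.
\end{theorem}

In both of our applications, $\mathcal A$ and $\mathcal N$ are locally Lipschitz on an interpolation space of order less than $1-1/q$. They are therefore H\"older continuous in time along the solution. If $\Psi_0\in X_1$, the linear theory \cite[Chapter 6]{Lu} then gives
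\begin{equation}\label{strict}
\Psi\in C([0,t_+);X_1)\cap C^1([0,t_+);X_0).
\end{equation}
The dependence on $t$ through $p_e$ is covered by adjoining $t$ to the unknowns.

\begin{proposition}\label{p-loc}
Fix $\eps>0$ and admissible data. Problem \eqref{mom}--\eqref{RP} has a unique maximal strong solution, meaning that $v,\theta>0$ and
\[
v\in C^1([0,t_+);W^{1,6}),\qquad \ww,\theta\in C([0,t_+);W^{2,6})\cap C^1([0,t_+);L^6),
\]
where the spaces for $\theta$ are taken in each phase. In particular, $E$ is continuous on $[0,t_+)$. For $t>0$, $v$ and $\ww$ are smooth in time with values in $W^{1,6}$ and $W^{2,6}$, and $\theta$ is $C^1$ in time with values in $H^1(\Omega)$ and $C^2$ with values in $L^2(\Omega)$.

If $t_+$ is finite, then \eqref{B} and a bound on $E+\nm{\nabla v}_6+\nm{\nabla\theta}_6$ cannot both hold on $[0,t_+)$.
\end{proposition}

\begin{proof}
The flux condition $\eps\kappa\theta_s(1-)=\kappa_lv(1)\theta_s(1+)$ depends on $v$. To remove this dependence, we reparametrize $[1,L]$ by
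\[
Y(s)=1+(L-1)\frac{v(1)x}{1+(v(1)-1)x},\qquad x=\frac{s-1}{L-1}.
\]
This is a diffeomorphism with $Y'(1)=v(1)$. Let $\tilde\theta=\theta$ in $G$ and $\tilde\theta=\theta\circ Y$ in $\Lambda$. Then
\begin{equation}\label{trans}
\eps\kappa\tilde\theta_s(1-)=\kappa_l\tilde\theta_s(1+).
\end{equation}
The equation in $\Lambda$ acquires a drift proportional to $v_t(1)=(\dv\ww)(1)$.

Write $\ww=\dot Zy+\ww^\circ$, and take $\Psi=(v,\ww^\circ,\dot Z,\tilde\theta-1)$ and $q=6$. Use the radial parts of the spaces
\begin{align*}
X_0&=W^{1,6}(G)\times L^6(G)\times\mathbb R\times L^6(\Omega),\\
X_1&=W^{1,6}(G)\times(W^{2,6}\cap W^{1,6}_0)(G)\times\mathbb R\times X_1^\theta .
\end{align*}
Here $X_1^\theta$ consists of the functions in $W^{1,6}_0(\Omega)$ that are $W^{2,6}$ in each phase and satisfy \eqref{trans}. Let $O$ be defined by $\min v>0$ and $\min\tilde\theta>0$. Admissible data lie in $X_1\cap O$, by \eqref{rad}.

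Solve \eqref{RP} for $\ddot Z$. Since $\nabla\dv\ww=\Delta\ww^\circ$, the system becomes
\[
v_t=\dv\ww^\circ+3\dot Z,\qquad \ww^\circ_t=\nu a\Delta\ww^\circ+\mathcal N_1,\qquad \ddot Z=\mathcal N_2,\qquad \tilde\theta_t=\alpha\Delta\tilde\theta+\mathcal N_3,
\]
where
\[
\mathcal N_1=-\eta^4\big(\nu v^{-2}(\dv\ww)\nabla v+\eps^{-1}\nabla p+\bg\big)-\mathcal N_2y .
\]
The coefficient $\alpha$ depends only on $v$, and is positive and continuous in each closed phase. The terms $\mathcal N_i$ are smooth functions, with values in $L^6$ or $\mathbb R$, of $v\in W^{1,6}$ and of $\ww,\tilde\theta$ in the phasewise $C^1$ norm.

In $X_\gamma$, the components $\ww^\circ$ and $\tilde\theta$ are phasewise $W^{5/3,6}$, and $W^{\beta,6}\subset C^1$ for every $\beta>3/2$. The principal part is triangular. Its nontrivial diagonal entries are a Dirichlet problem and a transmission problem with continuous coefficients, and these have maximal regularity \cite[Chapter 6]{PS}. Theorem \ref{t-abs} and \eqref{strict} now give existence, uniqueness and the stated regularity.

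Suppose that $t_+<\infty$ and that the stated bounds hold. Then $v$ is bounded in $W^{1,6}$ and Lipschitz in time with values in $L^2$. So $a$ and $\alpha$ extend continuously to $t=t_+$. The quantities $\ddot Z$, $\nm{\nabla p}_6$ and $\nm d_{H^1}$ are bounded, and hence so is $\nm\bg_6$. For every $\vartheta>0$ we get
\[
\nm{\mathcal N_1}_6\le C(1+\nm{\dv\ww}_\infty)\le\vartheta\nm{\ww^\circ}_{W^{2,6}}+C_\vartheta .
\]
Linear maximal regularity with coefficients continuous in time bounds $\ww^\circ$ in $W^{1,6}_tL^6\cap L^6_tW^{2,6}$ on $(0,t_+)$. Then $\nabla\ww$ is bounded and $v\in W^{1,6}_tW^{1,6}$. Consequently $\nm{\mathcal N_3}_{L^6}\le C(1+\nm{\nabla\tilde\theta}_{L^\infty})$, and the same argument bounds $\tilde\theta$. Thus $\Psi(t)$ has a limit in $O$ as $t\to t_+$, a contradiction.
\end{proof}

\section{Global solutions of the approximate model}\label{appB}

We prove Proposition \ref{p-lim}. In this appendix we omit the hats.

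\step{1} \emph{Local solutions.} Set $P=Z^{-1}\int\theta$, so that $a=P^{-1/3}\av\theta^{4/3}/\theta$. By \eqref{what} at $s=1$, the first equation in \eqref{lim} is equivalent to
\begin{equation}\label{B1}
\cp\theta_t=\kappa\dv(a\nabla\theta)+\theta\Xi/P,\qquad \Xi=\frac{\kappa(a\nabla\theta)(1)-\cp P\dot Z}{\cv Z}.
\end{equation}
Indeed, integrating \eqref{B1} over $G$ gives $\dot P=\Xi$.

We apply Theorem \ref{t-abs} to $(\theta-1,Z,\dot Z)$, with $q=16$ and the radial parts of $X_0=L^2\times\mathbb R^2$ and $X_1=(H^2\cap H_0^1)\times\mathbb R^2$. The principal part is $\kappa a\Delta/\cp$. The coefficient $a$ and the remaining terms depend smoothly on $\theta\in H^{7/4}\subset W^{1,4}$, and $X_\gamma\subset H^{7/4}\times\mathbb R^2$.

This gives a maximal solution with the regularity \eqref{strict}, and $t\nm{\theta_t}_{H^2}\in L^{16}$ near $t=0$. By interpolation, $\nm{\theta_t}_{H^{7/4}}\lesssim t^{-7/8}(t\nm{\theta_t}_{H^2})^{7/8}$. By H\"older's inequality, this is integrable near $t=0$. The bounds below are independent of $t<t_+$.

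\step{2} \emph{Pointwise bounds.} As in Proposition \ref{p-free}, the functional
\[
\mathcal F_0=\int\big(\cv\Phi(\theta)-\log v\big)+\tfrac12m\dot Z^2+\sigma R^2+\bar\sigma\bR^2+p_eZ
\]
satisfies
\begin{equation}\label{B2}
\dot{\mathcal F}_0+\kappa\int a\theta^{-2}|\nabla\theta|^2+b\dot Z^2=\dot p_eZ .
\end{equation}
By Jensen's inequality,
\[
\mathcal F_0\ge\tfrac13\cv\Phi(3PZ)-\tfrac13\log(3Z)+\tfrac12m\dot Z^2+\sigma R^2+p_eZ .
\]
Since $|\dot p_e|\le Cp_e1_{[0,t_e]}$, Gronwall's inequality bounds $\mathcal F_0$. Hence $Z$ and $P$ are bounded above and away from zero, and $\dot Z$ is bounded.

The potential temperature $\Theta=\theta P^{-1/\cp}$ satisfies
\begin{equation}\label{B3}
\cp\Theta_t=\kappa\dv(a\nabla\Theta),\qquad \Theta(1)=P^{-1/\cp}.
\end{equation}
By the maximum principle, $\Theta$ is bounded above and away from zero. So are $\theta$, $v$, $\eta$ and $a$.

\step{3} \emph{A bound for $\dot P$.} Let $\ell=\log\theta$. Since $a\nabla\theta=P\eta^4\nabla\ell$, and $s\eta_s$ is bounded by \eqref{rad}, we have
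\[
\ell_t-\alpha\ell_{ss}-\beta\ell_s=\dot P/(\cp P)\quad\text{for }\tfrac12<s<1,\qquad \ell(1)=0,
\]
where $\alpha>0$, $1/\alpha$ and $\beta$ are bounded. Also $|\ell|\le C$, and $|\ell(s,0)|\le C(1-s)$ on this interval.

Fix $t<t_+$ and let $\Gamma=\sup_{[0,t]}|\dot P|$. On the strip $1-1/k<s<1$, consider $B=M(1-e^{-k(1-s)})$ with $k=M(1+\Gamma)^{1/2}$. If $M$ is large, independently of $t$, then
\[
-\alpha B_{ss}-\beta B_s=Me^{-k(1-s)}(\alpha k^2+\beta k)\ge|\dot P|/(\cp P),
\]
and $B\ge|\ell|$ on the parabolic boundary of the strip. By comparison, $|\ell_s(1)|\le Mk$ on $[0,t]$. Now $\dot P=\Xi$ gives $\Gamma\le C(1+\Gamma)^{1/2}$. So $\Gamma\le C$.

\step{4} \emph{Regularity and convergence.} The boundary value in \eqref{B3} is now uniformly Lipschitz in time. The De Giorgi--Nash estimate up to the boundary \cite[Chapter III, Section 10]{LSU} bounds $\Theta$, and hence $a$, in a parabolic H\"older space $C^{\beta_0,\beta_0/2}$, uniformly on time intervals of length one.

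We now iterate the Schauder estimates \cite[Chapter IV]{Li}, starting with the one for equations in divergence form. Suppose that $\Theta$ is bounded in $C^{j+\beta_0,(j+\beta_0)/2}$ on $t\ge\tau$. Then so is $a$, because averaging preserves these spaces. Moreover, $P$ is bounded in $C^{(j+1+\beta_0)/2}$: for $j=0$ this follows from Step 3, and for $j\ge1$ from $\dot P=\Xi$ and the equation for $Z$. So $\Theta$ is bounded in $C^{j+1+\beta_0,(j+1+\beta_0)/2}$ on $t\ge\tau'$, for every $\tau'>\tau$.

Hence all derivatives are bounded away from $t=0$. By Theorem \ref{t-abs}, $t_+=\infty$.

The dissipation in \eqref{B2} is integrable on $(t_e,\infty)$. Since all derivatives are bounded, $\theta-1$ and $\dot Z$ tend to zero together with all their derivatives. Therefore $PZ\to\frac13$ and $P-\Sigma(Z)-p_\infty\to0$. It follows that $Z\to Z_\dagger$ and $P\to p_\dagger$. \qed

\end{document}
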